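\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[]{Singularity formation for the Schr\"odinger map on $\mathbb S^2$:\\ curves of finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 1-D Schr\"odinger map on $\mathbb S^2$, or equivalently the binormal flow, when the curve at time zero has finite total curvature and no cusp. No smallness is assumed, and the number and positions of the corners are arbitrary. We first show that there is a unique global solution, with curvature $O(|t|^{-1/2})$ near time zero. Then we compute the mean value of $|\widehat{T_x}(t)|^2$. It is constant for $t\neq0$, and it drops at $t=0$ exactly when there is a corner. Finally, we prove that $\|\widehat{T_x}(t)\|_{L^\infty}$ tends to infinity as $t\to0$ whenever there are two corners. Under mild assumptions, which hold for all polygonal lines with finitely many corners, the rate is exactly $\log(1/|t|)$.
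\end{abstract}

\section{Introduction}

\subsection{Critical data for the 1-D cubic Schr\"odinger equation}
The binormal flow $\chi_t=\chi_x\wedge\chi_{xx}$ moves arclength parametrized curves of $\R^3$. The tangent vector $T=\chi_x$ solves the Schr\"odinger map equation
\begin{equation}\label{SM}
T_t=(T\wedge T_x)_x,\qquad T(0)=T_0 .
\end{equation}
Complete $T$ into a direct orthonormal frame $(T,\Re N,\Im N)$ which is parallel:
\begin{equation}\label{frame}
T_x=\Re(\overline\psi N),\qquad N_x=-\psi T.
\end{equation}
Then, up to a phase depending on time, the filament function $\psi$ solves (\cite{Ha},\cite{Ko})
\begin{equation}\label{NLS}
i\psi_t+\psi_{xx}+\tfrac12|\psi|^2\psi=0 .
\end{equation}
This equation is well-posed in $H^s$ for $s>-\frac12$ \cite{HGKV}, and locally well-posed for $\widehat{\psi_0}\in L^p$, $1<p<\infty$ \cite{Gr}. Here $\hat f(\xi)=\int e^{-ix\xi}f(x)dx$. The scaling invariant class $\widehat{\psi_0}\in L^\infty$ is not covered, and for a Dirac mass the problem is ill-posed \cite{KPV}.

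A Dirac mass corresponds to a corner of the curve. We recall from \cite{GRV} that the self-similar solution $T^a(x/\sqrt t)$ has curvature $a/\sqrt t$ and torsion $x/2t$, and that $T^a(s)=A^\pm+O(1/|s|)$ as $s\to\pm\infty$. The angle $\phi$ between the unit vectors $A^-$ and $A^+$ is given by
\begin{equation}\label{angle}
\cos\tfrac\phi2=e^{-\pi a^2/2}.
\end{equation}

\subsection{Earlier results on curves with corners}
Banica and Vega solved \eqref{SM} for small perturbations of one corner \cite{BV15}, and for polygonal lines with corners at the integers \cite{BV20a}. In both cases uniqueness holds among filament functions of a prescribed form. We refer to \cite{BV24} for a survey, to \cite{BLTV} for rougher solutions in the lattice setting, and to \cite{JS} for a weak formulation with weak-strong uniqueness.

Our starting point is the main theorem of \cite{BV17}. For small perturbations of a self-similar solution it states that
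\begin{equation}\label{old}
\inf_{0<t\le1}\|\widehat{T_x}(t)\|_{L^\infty}>\|\widehat{T_x}(0)\|_{L^\infty},
\end{equation}
together with a similar inequality for $N$. Two refinements were obtained later for polygonal lines with corners at the integers. In \cite{BV20b} the quantity $\lim_{k\to\infty}\int_k^{k+1}|\widehat{T_x}|^2$ is shown to be conserved for $t>0$ and to jump at $t=0$. In \cite{BV22} a logarithmic growth of $\|\widehat{T_x}(t)\|_{L^\infty}$ is exhibited for two corners of equal angle, and for planar lines with equally spaced equal corners. We shall treat all curves of finite total curvature.

\subsection{Continuation through a curve of finite total curvature}
A {\it solution} of \eqref{SM} on a time interval containing $0$ is a measurable $\Sp$-valued map such that $t\mapsto\|T_x(t)\|_{L^\infty}$ is locally integrable and
\begin{equation}\label{weak}
T(t)=T_0+\partial_x\int_0^tT\wedge T_x\,ds\quad\mbox{in }\mathcal D'(\R),\mbox{ for all }t.
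\end{equation}
The associated curve is $\chi(t)=\chi_0+\int_0^tT\wedge T_x\,ds$.

Let $T_0:\R\to\Sp$ have bounded variation. We call $x_j$ its jump points, or corners, and $\phi_j\in(0,\pi]$ the angle between $T_0(x_j^-)$ and $T_0(x_j^+)$. The curvature measure $\mu$ equals $|dT_0|$ outside the corners and has mass $\phi_j$ at $x_j$. A {\it cusp} is a corner with $\phi_j=\pi$. We say that $T_0$ is {\it admissible} if it has bounded variation and no cusp. In that case $a_j$ is defined from $\phi_j$ by \eqref{angle}.

\begin{theorem}\label{th1}
i) For any measurable $T_0:\R\to\Sp$ there is at most one solution.\\
ii) If $T_0$ is admissible, there is a solution defined for all $t\in\R$, and
\begin{equation}\label{disp}
\|T_x(t)\|_{L^\infty}\le C|t|^{-1/2}e^{C|t|}.
\end{equation}
If $\mu(\R)<\pi$ the exponential factor can be removed, and $C$ depends only on $\mu(\R)$.\\
iii) If $T_0$ has bounded variation and a cusp, no solution on $[0,\tau]$ satisfies \eqref{disp}.
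\end{theorem}

Since $|T_x|=|\psi|$, part ii) is an $L^1$--$L^\infty$ dispersive estimate for \eqref{NLS}. The value $\pi$ is the threshold of \cite{KS} for the absence of solitons. The solutions of \cite{BV15}, \cite{BV17} and \cite{BV20a} satisfy \eqref{disp} and have admissible data, so by i) they coincide with ours.\footnote{The preprint \cite{BW} announces other evolutions of polygonal lines, which would contradict i). The frames there are defined by an overdetermined system whose coefficient, a linear Schr\"odinger wave with a change of time, does not satisfy the compatibility condition.}

\subsection{Jump and growth of the Fourier transform}
We use the energy of \cite{BV20b} in the weaker form of a Ces\`aro mean:
$$\Xi(f)=\lim_{R\to\infty}\frac1{2R}\int_{-R}^R|\widehat{f_x}(\xi)|^2d\xi .$$

\begin{theorem}\label{th2}
Let $T_0$ be admissible. For all $t\ne0$ the distributions $\widehat{T_x}(t)$ and $\widehat{N_x}(t)$ are in $L^2_{loc}$, and
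\begin{equation}\label{energy}
\Xi(T(t))=\Xi(N(t))=4\pi\sum_ja_j^2,\qquad\mbox{while}\qquad \Xi(T_0)=4\sum_j(1-e^{-\pi a_j^2}).
\end{equation}
Hence $\Xi(T(t))>\Xi(T_0)$ if and only if $T_0$ has a corner. Moreover $\|\widehat{T_x}(t)\|_{L^\infty}$ and $\|\widehat{N_x}(t)\|_{L^\infty}$ are at least $2(\pi\sum_j a_j^2)^{1/2}$ for all $t\neq0$.
\end{theorem}

For one corner $x_1$, of any parameter $a$, we have $\|\widehat{T_x}(0)\|_{L^\infty}\le2\sqrt{1-e^{-\pi a^2}}+\mu(\R\setminus\{x_1\})$. So \eqref{old} holds, with the infimum over all $t\ne0$, as soon as
\begin{equation}\label{small}
\mu(\R\setminus\{x_1\})<2\sqrt\pi\,a-2\sqrt{1-e^{-\pi a^2}} .
\end{equation}
The inequality of \cite{BV17} for $N$ extends to all $t\neq0$ as well, since its right-hand side is shown there to be less than $2\sqrt\pi a$. With two or more corners, the next result gives the strict inequality for small times with no size condition.

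\begin{theorem}\label{th3}
Let $T_0$ be admissible.\\
i) If $T_0$ has at least two corners, then $\|\widehat{T_x}(t)\|_{L^\infty}\to\infty$ as $t\to0$.\\
ii) Suppose moreover that for each $q\in\R$ there is $\beta>0$ with $\mu(\{0<|x-q|\le r\})=O(r^\beta)$ as $r\to0$. Then $\|\widehat{T_x}(t)\|_{L^\infty}\ge c\log(1/|t|)$ for some $c>0$ and all small $t\neq0$.\\
iii) If $\int|x|\,d\mu<\infty$, then $\|\widehat{T_x}(t)\|_{L^\infty}\le C\log(2/|t|)$ for $0<|t|\le1$.
\end{theorem}

In particular the norm is comparable to $\log(1/|t|)$ for every admissible polygonal line with a finite number, at least two, of corners, whatever their positions and angles.

\subsection{Link with fluid mechanics, and comments on the proofs}
For a vortex filament, $T$ is the direction of the vorticity, whose variation governs the regularity criterion of \cite{CFM}. Theorem \ref{th2} says that the energy found at small scales depends only on the corners, and not on the arcs joining them. Theorem \ref{th3} says that any two corners resonate. Two questions are left open. For a single corner, we do not know whether $\|\widehat{T_x}(t)\|_{L^\infty}$ stays bounded in general, nor whether \eqref{old} holds without \eqref{small}. Also, closed polygons have infinite total curvature as periodic curves, and they are not covered.

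We work with the Lax pair of \cite{Ta} and never solve \eqref{NLS} with rough data. The main new point is that the transfer matrix from $(0,x+4t\Re\lambda)$ to $(t,x)$ is bounded for $\lambda$ in the whole complex plane, and that its $\bar\partial$-derivative is given by the initial curve itself. Several other ideas are borrowed. Non-analytic extensions are used, at the level of scattering data, in the $\bar\partial$ method \cite{DMM}. The time evolution of Weyl solutions is used for uniqueness questions in \cite{Sa} and \cite{LY}. Our conserved quantity is a form of the transmission coefficient, as in \cite{KT} and \cite{KVZ}, written through the bicycle equation of \cite{BLPT}. The rescaling at a corner appears in \cite{BV20a}, and the resonance behind Theorem \ref{th3} is the one found in \cite{BV20b} and \cite{BV22}.

Since $-T(-t,x)$ is a solution whenever $T$ is, we consider only $t\ge0$.

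\section{The linear system}

Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices and $S=T\cdot\sigma$, so that $S^2=I$ and $SS_x=-S_xS=i(T\wedge T_x)\cdot\sigma$. For $\lambda=\omega+i\eta$ we consider
\begin{equation}\label{lax}
v_x=Uv,\quad v_t=Vv,\qquad U=i\lambda S,\quad V=2i\lambda^2S+\lambda SS_x .
\end{equation}
We have $U_t-V_x+[U,V]=\lambda(iS_t-(SS_x)_x)$, which vanishes by \eqref{SM}. We write $\|\cdot\|$ for the operator norm, and recall that $\|A^{-1}\|=\|A\|$ on $SL_2(\C)$.

\begin{lemma}\label{fund}
For any solution $T$ there is a unique continuous $\Phi(t,x,\lambda)\in SL_2(\C)$ with $\Phi(0,0,\lambda)=I$, $\Phi_x=U\Phi$ for all $t$, and $\Phi_t=V\Phi$ for a.e. $x$. It is entire in $\lambda$ and $\Phi(\bar\lambda)^*=\Phi(\lambda)^{-1}$.
\end{lemma}
\begin{proof}
Mollify $U,V$ in $x$. Then $\Omega^\delta=U^\delta_t-V^\delta_x+[U^\delta,V^\delta]=[U^\delta,V^\delta]-[U,V]^\delta$ tends to $0$ in $L^1_{loc}$, up to $t=0$. The propagator $X^\delta(t,x,y)$ of $U^\delta(t)$ from $y$ to $x$ satisfies
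$$X^\delta_t-V^\delta(t,x)X^\delta+X^\delta V^\delta(t,y)=\int_y^xX^\delta(t,x,z)\Omega^\delta(t,z)X^\delta(t,z,y)dz .$$
For a.e. $x$ we have $V^\delta(\cdot,x)\to V(\cdot,x)$ in $L^1_{loc}$. Thus the propagator $X$ of $U$ satisfies $X_t=V(t,x)X-XV(t,y)$ for a.e. $x$ and $y$. It is continuous, because $T$ is weakly-$*$ continuous in time. We fix such a $y$, solve the time equation there, and set $\Phi(t,x)=X(t,x,y)\Phi(t,y)$. The last assertions follow from $U(\bar\lambda)^*=-U(\lambda)$ and $V(\bar\lambda)^*=-V(\lambda)$.
\end{proof}

To a non-zero vector solution $v$ of \eqref{lax} we associate $u=\langle v,\sigma v\rangle/|v|^2\in\Sp$. Direct computations give
\begin{equation}\label{logv}
\partial_x\log|v|=-\eta\,u\cdot T,\qquad \partial_t\log|v|=-2\Im(\lambda^2)\,u\cdot T-\eta\,u\cdot(T\wedge T_x),
\end{equation}
\begin{equation}\label{ueq}
u_x=-2\omega\,T\wedge u-2\eta\,(T-(u\cdot T)u).
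\end{equation}
We define the transfer matrices
$$E(t,x,y,\lambda)=\Phi(t,x,\lambda)\Phi(0,y,\lambda)^{-1},\qquad Y(t,x,\lambda)=E(t,x,x,\lambda).$$
They are unitary for real $\lambda$. By \eqref{logv} and \eqref{lax},
\begin{equation}\label{Ybound}
\log\|Y\|\le2t|\Im\lambda^2|+|\eta|\int_0^t\|T_x\|_{L^\infty}ds,\qquad Y=I+\lambda\int_0^tSS_x\,ds+O(|\lambda|^2),
\end{equation}
the expansion at $\lambda=0$ being valid for a.e. $x$.

For $\eta>0$, a {\it Weyl solution} $v_\pm$ is a non-zero solution tending to $0$ as $x\to\pm\infty$. By \eqref{Ybound}, if this decay holds at one time then it holds at all times. Wronskians are constant, so $v_\pm$ is unique up to a scalar. We call $u_\pm$ the associated unit vector and $\alpha_\pm\in[0,\pi]$ the angle between $u_\pm$ and $\pm T$. When $T(t)$ is Lipschitz, \eqref{ueq} gives
\begin{equation}\label{alpha}
\partial_x\alpha_-\le-2\eta\sin\alpha_-+|T_x|,\qquad -\partial_x\alpha_+\le-2\eta\sin\alpha_++|T_x| ,
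\end{equation}
and the same holds for the angles defined from any solution. The two signs are exchanged by $(x,T)\mapsto(-x,-T)$, so in the next two lemmas we argue only for $v_-$.

\begin{lemma}\label{lip}
If $T(t)$ is $L$-Lipschitz and $\eta\ge L>0$, then $v_\pm$ exist and $\alpha_\pm\le L/\eta$ at time $t$. No non-zero solution tends to $0$ at both ends.
\end{lemma}
\begin{proof}
By \eqref{alpha} the condition $\alpha_-\le L/\eta$ is preserved as $x$ increases. Take the solutions with $\alpha_-(-k)=0$, normalized by $|v(0)|=1$. A subsequence converges to a solution with $\alpha_-\le L/\eta\le1$ on $\R$. It satisfies $\partial_x\log|v|=\eta\cos\alpha_-\ge\eta/2$, so it decays at $-\infty$ and grows at $+\infty$.
\end{proof}

Now let $T_0$ be admissible. As $\mu$ is finite and its atoms are less than $\pi$, there are $M$, $\varepsilon\in(0,\frac\pi2)$ and $\ell\in(0,\infty]$ such that
\begin{equation}\label{H}
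\mu(\R)\le M,\qquad \mu(J)\le\pi-2\varepsilon\quad\mbox{for all intervals $J$ with }|J|\le\ell .
\end{equation}
We set $K=M/(2\ell\sin\varepsilon)$ and $c_0=\frac2\pi\sin\varepsilon$. If $\mu(\R)<\pi$ we take $\ell=\infty$, so that $K=0$.

We call a datum {\it regular} if it is smooth and constant near $+\infty$ and near $-\infty$. Any admissible datum can be approximated by regular ones as follows. Write $T_0(x)=\gamma(\mu((-\infty,x]))$, where $\gamma:[0,\mu(\R)]\to\Sp$ is $1$-Lipschitz and crosses the jumps along geodesics. Take smooth $1$-Lipschitz curves $\gamma_k$ in $\Sp$ converging uniformly to $\gamma$. Let $\mu_k$ be the mollification of $\mu|_{[-k,k]}$ at scale $1/k$, and set
\begin{equation}\label{approx}
T_0^k(x)=\gamma_k\big(\mu((-\infty,-k))+\mu_k((-\infty,x])\big).
\end{equation}
Then $T^k_0$ is regular and $|\partial_xT_0^k|\le\mu_k$, so \eqref{H} holds with the same constants. Also $T_0^k\to T_0$ outside the corners, and $\mu_k\to\mu$ narrowly.

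\begin{lemma}\label{init}
Under \eqref{H}, for $\eta\geq K$ and $\eta>0$ the Weyl solutions exist. At time zero and outside the corners,
\begin{equation}\label{alpha0}
\alpha_\pm(y)\le\pi-\varepsilon,\qquad \alpha_\pm(y)\le\int_{\pm(z-y)>0}e^{-c_0\eta|y-z|}d\mu(z).
\end{equation}
\end{lemma}
\begin{proof}
For a regular datum, $\alpha_-=0$ near $-\infty$. If $\alpha_-$ reached $\pi-\varepsilon$, it would go from $\varepsilon$ to $\pi-\varepsilon$ on an interval $J$ while staying between these values. Then \eqref{alpha} would give
$$\pi-2\varepsilon\le\mu(J)-2\eta|J|\sin\varepsilon .$$
This contradicts \eqref{H} if $|J|\le\ell$, and the choice of $K$ if $|J|>\ell$. Hence $2\sin\alpha_-\ge c_0\alpha_-$ everywhere, and Gronwall's lemma gives \eqref{alpha0}.

In general we use \eqref{approx}, normalize $|v_-^k(0)|=1$ and extract a limit. It satisfies \eqref{alpha0}. So $\alpha_-\to0$ at infinity, and the limit decays at $-\infty$ by \eqref{logv}.
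\end{proof}

\section{Proof of Theorem \ref{th1}}

\subsection{Uniqueness}
Let $T,\tilde T$ be two solutions with the same datum, and let $L(s)$ be the larger of their Lipschitz constants at time $s$. We fix $t$ with $L(t)<\infty$, and $x$ outside a null set. The function
$$F(\lambda)=\tilde Y(t,x,\lambda)Y(t,x,\lambda)^{-1}$$
is entire and unitary on $\R$, and $F(0)=I$.

For $\eta\geq\eta_0=1+L(t)$ both solutions have Weyl solutions, by Lemma \ref{lip}. Since the data agree, we can take $v_\pm=\tilde v_\pm$ at time zero. Then $Fv_\pm(t,x)=\tilde v_\pm(t,x)$. Lemma \ref{lip} at time $s$ gives $|u_\pm\mp T|\le2\min(1,L(s)/\eta)$. So by \eqref{logv} and dominated convergence,
$$\Big|\log\frac{|v_\pm(t,x)|}{|v_\pm(0,x)|}\pm2t\,\Im\lambda^2\Big|\le2\int_0^t\min\Big(1,\frac{L(s)}\eta\Big)\big(4|\omega|\eta+\eta L(s)\big)ds\le C|\omega|+o(\eta)$$
as $\eta\to\infty$. The same holds for $\tilde v_\pm$. As $\alpha_\pm\le1$ at time $t$, the unit vectors $v_\pm/|v_\pm|$ have there a determinant of modulus at least $\cos1$. We conclude that $\log\|F\|\le C+C|\omega|+o(\eta)$ for $\eta\ge\eta_0$.

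Together with \eqref{Ybound} for $|\eta|\le\eta_0$ and with $\|F(\bar\lambda)\|=\|F(\lambda)\|$, this shows that $F$ has exponential type and that $\log\|F(i\eta)\|=o(|\eta|)$. A function of exponential type that is bounded on $\R$ and has this growth on $i\R$ is bounded, by the Phragm\'en--Lindel\"of principle \cite[Theorem 6.2.4]{Bo}. Hence $F\equiv I$. Now $F'(0)=0$ and \eqref{Ybound} give $\int_0^tT\wedge T_x\,ds=\int_0^t\tilde T\wedge\tilde T_x\,ds$. By \eqref{weak} we get $T(t)=\tilde T(t)$ for a.e. $t$, and then for all $t$ by weak continuity.

\subsection{The estimate for regular data}\label{apriori}
Let $T_0$ be regular and satisfy \eqref{H}. Its filament function is in $\mathcal C_c^\infty$, and \eqref{NLS} preserves the Schwartz class \cite{HNT}. So Hasimoto's construction gives a global smooth solution with $T_x$ continuous in time with values in the Schwartz class. In particular $T(t,\pm\infty)=T_0(\pm\infty)$. In this subsection $C$ depends only on $M$ and $\varepsilon$.

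\smallskip
{\it Step 1: the Jost solutions.} Let $\eta\geq K$, $\eta>0$. Take unit vectors $e_\pm$ with $S_0(\pm\infty)e_\pm=\pm e_\pm$, and normalize $v_\pm(0,x)=e^{\pm i\lambda x}e_\pm$ near $\pm\infty$. We set
$$m_\pm=e^{\mp i(\lambda x+2\lambda^2t)}v_\pm,\qquad m=(m_+,m_-).$$
These are holomorphic in $\lambda$. The time equation shows that $m_\pm(t,x)\to e_\pm$ as $x\to\pm\infty$, for all $t$. By \eqref{logv},
$$\partial_x\log|m_\pm|=\pm\eta(1-\cos\alpha_\pm),$$
so $|m_\pm|\le1$ everywhere. The determinant of $m$ does not depend on $(t,x)$. We compute it at $t=0$, $x\to+\infty$, where $\alpha_\pm\to0$. Using \eqref{alpha0},
$$|\det m|=|m_-(0,+\infty)|\ge\exp\Big(-\frac{\pi\eta}2\int\alpha_-dx\Big)\ge e^{-\pi M/2c_0}.$$
Therefore $\|m\|+\|m^{-1}\|\le C$.

We define $P=m\sigma_3m^{-1}$, and we extend it to the lower half-plane by $P(\bar\lambda)=P(\lambda)^*$. It is bounded and holomorphic in $|\eta|>K$, and
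\begin{equation}\label{Pprop}
P^2=I,\qquad P_x=i\lambda[S,P],\qquad P(t,x)=E(t,x,y)P(0,y)E(t,x,y)^{-1}.
\end{equation}
Since $|(P-S)m_\pm|=2|m_\pm|\sin\frac{\alpha_\pm}2$, we have $\|P-S\|\le C(\alpha_++\alpha_-)$. Thus, by Lemmas \ref{lip} and \ref{init},
\begin{equation}\label{PS}
\lim_{\eta\to\infty}P(t,x,i\eta)=S(t,x),\qquad\|P(0,y,\lambda)-S_0(y)\|\le C\int e^{-c_0|\eta||y-z|}d\mu(z).
\end{equation}

{\it Step 2: transfer along the rays.} We fix $t>0$ and $x$, and set
$$y(\lambda)=x+4t\Re\lambda,\qquad G(\lambda)=E(t,x,y(\lambda),\lambda).$$
We claim that
\begin{equation}\label{G}
\|G(\lambda)\|\le Ce^{5K^2t}\qquad\mbox{for all }\lambda\in\C .
\end{equation}
Fix $y$ and let $\omega_0=(y-x)/4t$. For $\eta\ge K$ we have $E=m(t,x)e^{i\theta\sigma_3}m(0,y)^{-1}$ with $\theta=\lambda(x-y)+2\lambda^2t$. Since $\Im\theta=4t\eta(\omega-\omega_0)$, and by symmetry,
$$\|E(t,x,y,\lambda)\|\le Ce^{4t|\eta||\omega-\omega_0|}\qquad\mbox{for }|\eta|\ge K .$$
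In the strip $|\eta|\le K$ the entire function $e^{-t(\lambda-\omega_0)^2}E$ tends to $0$ at infinity, by \eqref{Ybound} and \eqref{logv}. On the boundary it is at most $Ce^{5K^2t}$, so the maximum principle gives the same bound inside. Taking $\omega=\omega_0$ in both regions we get \eqref{G}.

\smallskip
{\it Step 3: a $\bar\partial$ formula.} Let $H=\max(K,t^{-1/2})$. Take a smooth $\vartheta(\eta)\in[0,1]$, equal to $1$ for $|\eta|\le H$ and to $0$ for $|\eta|\ge2H$, with $|\vartheta'|\le2/H$. With $y=y(\lambda)$ we define the bounded function
$$\mathcal R(\lambda)=\vartheta(\eta)\,G(\lambda)S_0(y)G(\lambda)^{-1}+(1-\vartheta(\eta))P(t,x,\lambda).$$
As $\partial_yE=-i\lambda ES_0(y)$, we have $\partial_y(ES_0E^{-1})=ES_0'E^{-1}$. Also $\bar\partial y=2t$. Using \eqref{Pprop} we obtain
$$f:=\bar\partial\mathcal R=G\Big(2t\,\vartheta\,S_0'(y)+\frac i2\vartheta'\,\big(S_0(y)-P(0,y,\lambda)\big)\Big)G^{-1}.$$
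So $f$ is supported in $|\eta|\le2H$, and by \eqref{PS} and \eqref{G},
\begin{equation}\label{f}
\|f(\lambda)\|\le Ce^{10K^2t}\,t\,\nu(y(\lambda)),\qquad \nu(y)=|T_0'(y)|+\frac1{tH}\int e^{-c_0H|y-z|}d\mu(z).
\end{equation}
The function $\nu$ is bounded and decays exponentially. Since $tH^2\ge1$ we have $\int\nu\le C$, and therefore
\begin{equation}\label{fL1}
\int_\C\|f\|\,dA\le Ce^{10K^2t}H .
\end{equation}
The difference between $\mathcal R$ and the Cauchy transform of $f$ is entire and bounded. Its constant value is given by \eqref{PS}:
\begin{equation}\label{cauchy}
\mathcal R(\lambda)=S(t,x)+\frac1\pi\int_\C\frac{f(\zeta)}{\lambda-\zeta}\,dA(\zeta).
\end{equation}
In particular, as $\lambda\to i\infty$ along the imaginary axis, and locally uniformly in $x$,
$$P=S+\frac W\lambda+\frac{W_1}{\lambda^2}+O(|\lambda|^{-3}),\qquad W=\frac1\pi\int_\C f\,dA,\quad W_1=\frac1\pi\int_\C\zeta f\,dA.$$
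We insert this in \eqref{Pprop}. The identity $P^2=I$ gives $SW=-WS$. The equation for $P_x$, read in the sense of distributions, gives
\begin{equation}\label{W}
S_x=2iSW,\qquad W_x=i[S,W_1].
\end{equation}
From the first identity and \eqref{fL1} we conclude that
\begin{equation}\label{disp2}
\|T_x(t)\|_{L^\infty}\le Ce^{10K^2t}\max(K,t^{-1/2}).
\end{equation}

\subsection{Existence, and the case of a cusp}\label{exist}
Let $T^k$ be the solutions with data \eqref{approx}. By \eqref{disp2} and \eqref{weak}, on compact subsets of $t>0$ they are uniformly Lipschitz in $x$ and $\frac12$-H\"older in $t$. So a subsequence converges locally uniformly to an $\Sp$-valued map $T$ satisfying \eqref{disp2}. Then $T^k\wedge T^k_x$ converges weakly to $T\wedge T_x$, and it is $O(t^{-1/2})$ uniformly in $k$. Thus \eqref{weak} passes to the limit, which proves ii).

The matrices $\Phi^k$ are locally equicontinuous up to $t=0$, and any limit solves \eqref{lax}. Hence $\Phi^k\to\Phi$, and \eqref{G} holds for every admissible datum.

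For iii), suppose that $T_0(p^\pm)=\pm A$ and that $T$ satisfies \eqref{disp}. By the same compactness argument, the maps $T(r^2t,p+rx)$ converge along a sequence $r\to0$ to a solution with datum $A\operatorname{sgn}x$, Lipschitz for $t>0$. Take $e\neq0$ with $(A\cdot\sigma)e=e$. For $\lambda=i\eta$ the function $e^{-\eta|x|}e$ solves the space equation at time zero and decays at both ends. Its evolution decays at both ends at time $1$. For large $\eta$ this contradicts Lemma \ref{lip}. \qed

\section{Proof of Theorem \ref{th2}}

By Wiener's theorem on Fourier transforms of measures, $\Xi(T_0)=\sum_j|T_0(x_j^+)-T_0(x_j^-)|^2$. This is $4\sum_j\sin^2\frac{\phi_j}2$, the value given in \eqref{energy}.

For positive times we take $\lambda=i\kappa$ with $\kappa>K$, and we write $r=-u_-$ and $\alpha=\alpha_-$. Then $\alpha$ is the angle between $r$ and $T$, and \eqref{ueq} becomes the bicycle equation
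\begin{equation}\label{bike}
r_x=2\kappa\,(T-(r\cdot T)r).
\end{equation}
We define
$$\rho=\kappa(1-\cos\alpha)=\frac\kappa2|r-T|^2,\qquad \mathcal A_\kappa(t)=\int\rho(t,x)\,dx .$$
By \eqref{alpha0}, $\mathcal A_\kappa(0)$ is finite. We shall show that $\mathcal A_\kappa$ is conserved, and then compute its limit as $\kappa\to\infty$ at time zero and at time $t$.

\smallskip
{\it Conservation.} By \eqref{logv}, $\partial_x\log|v_-|=\kappa-\rho$ and
$$|\partial_t\log|v_-||\le\kappa\sin\alpha\,|T_x|\le\sqrt{2\kappa\rho}\,|T_x| .$$
For a real $\varphi\in\mathcal C_c^\infty$ let $J(t)=\int\rho\varphi^2=\kappa\int\varphi^2+2\int\varphi\varphi'\log|v_-|$. Then $|J'|\le2\sqrt{2\kappa J}\,\|T_x\|_{L^\infty}\|\varphi'\|_{L^2}$, so
$$|\sqrt{J(t)}-\sqrt{J(0)}|\le\sqrt{2\kappa}\,\|\varphi'\|_{L^2}\int_0^t\|T_x\|_{L^\infty}ds .$$
Taking cutoffs $\varphi(x/R)$ that increase to $1$ we get $\mathcal A_\kappa(t)=\mathcal A_\kappa(0)$.

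\smallskip
{\it The limit at time zero.} Let $h=-\log\cos\frac\alpha2=-\frac12\log\frac{1+r\cdot T_0}2$. By \eqref{alpha0} this function has locally bounded variation and tends to $0$ at $\pm\infty$. Let $d^cT_0$ be the non-atomic part of $dT_0$. By \eqref{bike} we have $r_x\cdot T_0=2\rho\,(1+r\cdot T_0)$. So the chain rule and $\int dh=0$ give
\begin{equation}\label{A0}
\mathcal A_\kappa(0)=-\int\frac{r\cdot d^cT_0}{2(1+\cos\alpha)}+\sum_j\big(h(x_j^+)-h(x_j^-)\big).
\end{equation}
By \eqref{alpha0}, for every $x$,
$$\alpha(x^-)\le\int_{(-\infty,x)}e^{-c_0\kappa(x-z)}d\mu(z)\underset{\kappa\to\infty}\longrightarrow0 .$$
Since $T_0\cdot d^cT_0=0$ we have $|r\cdot d^cT_0|\le\sin\alpha\,|d^cT_0|$. As $\alpha\le\pi-\varepsilon$, the integral in \eqref{A0} tends to $0$ by dominated convergence. At a corner $r$ is continuous, so $|\alpha(x_j^+)-\phi_j|\le\alpha(x_j^-)$, and the $j$-th term of the sum is at most $C\phi_j$ in modulus. Therefore
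\begin{equation}\label{Alim}
\lim_{\kappa\to\infty}\mathcal A_\kappa(0)=-\sum_j\log\cos\frac{\phi_j}2=\frac\pi2\sum_ja_j^2 .
\end{equation}

{\it The limit at time $t>0$.} Now $T(t)$ is $L$-Lipschitz for some $L$. For large $\kappa$, Lemma \ref{lip} shows that $w=r-T$ satisfies $|w|\le L/\kappa$, and we know that $\|w\|_{L^2}^2=2\mathcal A_\kappa/\kappa$. Equation \eqref{bike} reads
$$w_x+2\kappa w=-T_x+\kappa|w|^2r .$$
Let $\mathcal K=(2\kappa+\partial_x)^{-1}$, the convolution with $e^{-2\kappa x}{\bf 1}_{x>0}$. Its norm on $L^2$ is $1/2\kappa$, so
$$\|\mathcal KT_x+w\|_{L^2}\le\frac L{2\kappa}\|w\|_{L^2}.$$
In particular $\mathcal KT_x\in L^2$, so $\widehat{T_x}\in L^2_{loc}$. By Plancherel's theorem and \eqref{Alim},
$$\kappa\int\frac{|\widehat{T_x}(t,\xi)|^2}{4\kappa^2+\xi^2}d\xi=2\pi\kappa\|\mathcal KT_x\|_{L^2}^2=4\pi\mathcal A_\kappa\big(1+O(L/\kappa)\big)\longrightarrow\frac\pi2\cdot4\pi\sum_ja_j^2 .$$
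We use Karamata's Tauberian theorem for the Stieltjes transform \cite[Theorem 1.7.4]{BGT}: if $g\ge0$ and $\kappa\int g(\xi)(4\kappa^2+\xi^2)^{-1}d\xi\to\frac\pi2A$, then $\frac1{2R}\int_{-R}^Rg\to A$. It gives the value of $\Xi(T(t))$.

\smallskip
{\it The normal vector.} For $b$ bounded and Lipschitz and $g$ bounded we have $\mathcal K(bg)=b\,\mathcal Kg-\mathcal K(b'\,\mathcal Kg)$. Hence
$$\|\mathcal K(bg)-b\,\mathcal Kg\|_{L^2}\le\frac{\|b'\|_{L^\infty}}{2\kappa}\|\mathcal Kg\|_{L^2}.$$
Applied to $\psi=N\cdot T_x$, this shows that $\mathcal K\psi\in L^2$. Applied to the two equations \eqref{frame}, it shows that both $\|\mathcal KT_x\|_{L^2}$ and $\|\mathcal KN_x\|_{L^2}$ equal $(1+O(L/\kappa))\|\mathcal K\psi\|_{L^2}$. The Tauberian theorem then gives $\Xi(N(t))=\Xi(T(t))$. The bounds in $L^\infty$ follow from \eqref{energy}. \qed

\section{Proof of Theorem \ref{th3}}

In this section $0<t\le1$, and the constants may depend on $\mu$.

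\subsection{The lower bounds}
Let $a(q)=a_j$ if $q=x_j$, and $a(q)=0$ if $q$ is not a corner. We first choose a corner $p$ and $d\ne0$ such that
\begin{equation}\label{choice}
a(p+d)>a(p-d).
\end{equation}
The maximum of $a(\cdot)$ is attained on a finite set, and we let $p+d$ be the leftmost point of this set. If the set has other points, we let $p$ be the rightmost one. Otherwise we let $p$ be any other corner. In both cases the maximum is not attained at $p-d$.

We shall detect near $p$ the waves emitted from $p\pm d$ by means of the Galilean symmetry. For $\omega\in\R$ we define $T^\omega$ by
$$S^\omega(t,x+4\omega t)=\Phi(t,x,\omega)^{-1}S(t,x)\Phi(t,x,\omega).$$
If $T$ is smooth, then $\Phi(\omega)^{-1}\Phi(\omega+\lambda)$ solves \eqref{lax} for $S^\omega$ in the variables $(t,x+4\omega t)$, so $T^\omega$ is a solution. By the approximation of \S\ref{exist} this remains true for admissible data. Since $dS_0^\omega=\Phi^{-1}dS_0\,\Phi$ with $\Phi$ unitary and continuous, the datum of $T^\omega$ has the same curvature measure $\mu$.

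Conjugation by $\Phi(t,x,\omega)$ acts on vectors as a rotation $\mathcal O(x)$, and $(\mathcal OA)_x=\mathcal O(A_x+2\omega T\wedge A)$. As $T\wedge N=-iN$, the vector $e^{2i\omega x}\mathcal ON$ is a parallel normal vector for $T^\omega$. So the filament functions are related by
\begin{equation}\label{gal}
\psi^\omega(t,x+4\omega t)=e^{2i\omega x}\psi(t,x).
\end{equation}

Let $\Lambda\geq1$ be such that
\begin{equation}\label{Lambda}
\mu(\{0<|y-q|\le6\Lambda\sqrt t\})\le\Lambda^{-2}\qquad\mbox{for }q\in\{p,p+d,p-d\}.
\end{equation}
We compare $T^\omega$ with the self-similar solution centered at $q$ whose datum has the same one-sided limits at $q$. By Lemma \ref{stab} below there is a rotation $\Theta$ such that
\begin{equation}\label{close}
|T^\omega(t,q+\sqrt ts)-\Theta T^{a(q)}(s)|\le C\Lambda^{-1/2}\qquad\mbox{for }|s|\le\Lambda,
\end{equation}
with $C$ independent of $\omega$. The profile $T^a$ has filament function $ae^{is^2/4}$ and parallel normal vector $N^a=(n+ib)e^{is^2/4}$, where $n,b$ are its Frenet vectors.

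We set $R=\Lambda^{1/6}$, $\Omega=d/2\sqrt t$ and $\Psi(s)=\sqrt t\,\psi(t,p+\sqrt ts)$. We use \eqref{close} three times, together with Lemma \ref{frames} below. Here $\delta=C\Lambda^{-1/2}$, so that $R^{3/2}\delta^{1/2}\le C$. With $(\omega,q)=(0,p)$, and after a rotation and a change of phase of $N$, we get
$$|N(t,p+\sqrt ts)-N^{a(p)}(s)|\le C/R\qquad\mbox{for }|s|\le R .$$
With $(\omega,q)=(\pm d/4t,p\pm d)$, and using \eqref{gal}, we get real numbers $\gamma_\pm$ such that
$$\Big|\int g(s)\big(e^{\pm i\Omega s}\Psi(s)-e^{i\gamma_\pm}a(p\pm d)e^{is^2/4}\big)ds\Big|\le C\|g\|_{W^{1,\infty}}$$
for all Lipschitz $g$ supported in $[-R,R]$.

Fix a real $\varphi\in\mathcal C_c^\infty(-1,1)$ equal to $1$ near $0$, and consider
$$\mathcal I=\int\varphi\Big(\frac sR\Big)e^{i\Omega s}\,\partial_s\big[T(t,p+\sqrt ts)\big]ds=\frac12\int\varphi\Big(\frac sR\Big)e^{i\Omega s}\big(\Psi\overline N+\overline\Psi N\big)ds .$$
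On the one hand $|\mathcal I|\le\|\hat\varphi\|_{L^1}\|\widehat{T_x}(t)\|_{L^\infty}$. On the other hand $\Psi$ is bounded by \eqref{disp}, so we can replace $N$ by $N^{a(p)}$ with a bounded error. Taking $g=\varphi(\cdot/R)\overline{N^{a(p)}}$ we obtain
$$\mathcal I=\frac12\Big(e^{i\gamma_+}a(p+d)\overline{Z_R}+e^{-i\gamma_-}a(p-d)Z_R\Big)+O(1),\qquad Z_R=\int\varphi\Big(\frac sR\Big)(n+ib)\,ds .$$
The Appendix shows that $|Z_R|\ge c\log R-C$ with $c>0$. In view of \eqref{choice},
$$\|\widehat{T_x}(t)\|_{L^\infty}\ge c\log\Lambda-C .$$
Any fixed $\Lambda$ satisfies \eqref{Lambda} for small $t$, which gives i). Under the hypothesis of ii), let $\beta$ be the smallest of the three exponents. Then $\Lambda=t^{-\epsilon}$ satisfies \eqref{Lambda} for small $t$ if $0<\epsilon<\beta/(4+2\beta)$, which gives ii). It remains to prove the two lemmas.

\begin{lemma}\label{stab}
Let $T_0,\tilde T_0$ satisfy \eqref{H}, and let $0<t\le1$ and $\Lambda\ge1$. If $|T_0-\tilde T_0|\le\Lambda^{-2}$ a.e. on $|y-q|\le6\Lambda\sqrt t$, then
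$$|T(t,x)-\tilde T(t,x)|\le C(M,\varepsilon,\ell)\,\Lambda^{-1/2}\qquad\mbox{for }|x-q|\le\Lambda\sqrt t .$$
\end{lemma}
\begin{proof}
We translate and rescale so that $q=0$ and $t=1$. The bounds $\|G\|\le C$ and $|T_x(s)|\le Cs^{-1/2}$, $s\le1$, are preserved. For $|x|\le2\Lambda$ the function $F=\tilde GG^{-1}$ is bounded and locally Lipschitz in $\lambda$, and
$$\bar\partial F=-2i\lambda\,\tilde G\,(\tilde S_0-S_0)(x+4\Re\lambda)\,G^{-1}.$$
Near $\lambda=0$ we have $G=Y+O(|\lambda|^2)$. So by \eqref{Ybound}, for a.e. $x$ the function $g=(F-I)/\lambda$ is continuous at $0$, with
$$g(0)=iQ(x)\cdot\sigma,\qquad Q=\int_0^1(\tilde T\wedge\tilde T_x-T\wedge T_x)\,ds .$$
We have $\|\bar\partial g\|\le C\Lambda^{-2}$ in the disc $|\lambda|\le\Lambda$, and $\|g\|\le C/\Lambda$ on its boundary. The Cauchy--Pompeiu formula gives $|Q(x)|\le C/\Lambda$. By \eqref{weak}, $Q'=(\tilde T-T)(1)-(\tilde T_0-T_0)$. We average this identity over $[x,x+\Lambda^{-1/2}]$ and use that $T(1)$ and $\tilde T(1)$ are Lipschitz.
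\end{proof}

\begin{lemma}\label{frames}
Let $R\geq1$ and let $T,\tilde T:[-R,R]\to\Sp$ be $L$-Lipschitz, with $|T-\tilde T|\le\delta$. Then there are $\gamma\in\R$ and $C=C(L)$ such that, for all Lipschitz $g$ supported in $[-R,R]$,
$$|N-e^{i\gamma}\tilde N|\le C\sqrt{\delta R},\qquad\Big|\int g\,(\psi-e^{i\gamma}\tilde\psi)\Big|\le CR^{3/2}\delta^{1/2}\|g\|_{W^{1,\infty}} .$$
\end{lemma}
\begin{proof}
We may assume $\delta\le2$. After changing the phase of $\tilde N$ we have $|N(0)-\tilde N(0)|\le C\delta$, and we take $\gamma=0$. Since $T\cdot\tilde N$ and $\tilde T\cdot N$ are $O(\delta)$, \eqref{frame} shows that $|N-\tilde N|^2=4-2\Re(N\cdot\overline{\tilde N})$ has derivative $O(\delta)$. This is the first bound. For the second we write $\psi-\tilde\psi=(N-\tilde N)\cdot T'+\tilde N\cdot(T-\tilde T)'$ and integrate the last term by parts.
\end{proof}

\subsection{The upper bound}
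The data \eqref{approx} have uniformly bounded first moments, and $T^k(t)\to T(t)$ in $\mathcal S'$. So it is enough to prove iii) for regular data, with a constant depending only on \eqref{H} and on a bound for $\int|x|d\mu$. We use the notation of \S\ref{apriori}. Now $H\le Ct^{-1/2}$ and $\int(1+|z|)\nu(z)dz\le C$.

For $\omega\in\R$ let $y=x+4t\omega$, $D(x)=\mathcal R(\omega)-S(t,x)$ and $\Pi_\pm=\frac12(I\pm S)$. Since $\mathcal R(\omega)=GS_0(y)G^{-1}$ with $G$ unitary,
$$D_x=i\omega[S,D]-S_x+O(|T_0'(y)|).$$
As $\Pi_+[S,D]\Pi_-=2\Pi_+D\Pi_-$, this yields
\begin{equation}\label{ibp}
e^{-2i\omega x}\Pi_+S_x\Pi_-=-\big(e^{-2i\omega x}\Pi_+D\Pi_-\big)_x+\frac{e^{-2i\omega x}}2\big(S_xD\Pi_--\Pi_+DS_x\big)+O(|T_0'(y)|).
\end{equation}
Writing $\zeta=\frac{z-x}{4t}+i\eta$ in \eqref{cauchy}, we have
$$D=\frac1\pi\iint\frac{f\,dz\,d\eta}{y-z-4it\eta},\qquad 4tW=\frac1\pi\iint f\,dz\,d\eta,\qquad\|f\|\le Ct\,\nu(z){\bf 1}_{|\eta|\le2H}.$$
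In particular $D\to0$ as $|x|\to\infty$. Let $k(y)=y/(1+y^2)$. For $0<|b|\le C$,
$$\int\Big|\frac1{y-z-ib}-k(y)\Big|dy\le C\big(\log(2+|z|)+|\log|b||\big).$$
The majorant of $f$ does not depend on $x$, so
\begin{equation}\label{DW}
\int\|D-4t\,k(y)W\|\,dx\le CtH\log\frac2t\le C\sqrt t\,\log\frac2t .
\end{equation}
By \eqref{W} we have $W=\frac1{2i}SS_x$, hence $S_xW\Pi_--\Pi_+WS_x=\frac i2|T_x|^2S$. We integrate \eqref{ibp} and use \eqref{DW} with $|T_x|\le Ct^{-1/2}$. Setting $B=t|T_x|^2S$, we get
$$\int e^{-2i\omega x}\Pi_+S_x\Pi_-\,dx=i\int e^{-2i\omega x}B(x)\,k(x+4t\omega)\,dx+O\Big(\log\frac2t\Big).$$
We add the adjoint of the same identity for $-\omega$. Since $S_x=\Pi_+S_x\Pi_-+\Pi_-S_x\Pi_+$,
\begin{equation}\label{main}
\widehat{S_x}(t,2\omega)=i\int e^{-2i\omega x}B\,k_\omega\,dx+O\Big(\log\frac2t\Big),\qquad k_\omega(x)=k(x+4t\omega)-k(x-4t\omega).
\end{equation}
We have $\|B\|\le C$, $\|k_\omega\|_{L^1}\le C\log(2+t|\omega|)$ and $\|k_\omega'\|_{L^1}\le C$. So the integral in \eqref{main} is bounded for $|\omega|\le1/t$.

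For larger $\omega$ we need a bound on $B_x$. From \eqref{W}, $W^2=\frac14|T_x|^2I$ and $\tr(W[S,W])=0$ we get
$$\frac12\partial_x|T_x|^2=2i\tr\Big(W\Big[S,W_1+\frac x{4t}W\Big]\Big),\qquad W_1+\frac x{4t}W=\frac1\pi\int_\C\Big(\frac z{4t}+i\eta\Big)f\,dA .$$
By \eqref{f} the last integral is $O(t^{-3/2})$. Thus $|\partial_x|T_x|^2|\le Ct^{-2}$, and $\|B_x\|\le C/t$. For $|\omega|\ge1/t$ an integration by parts bounds the integral in \eqref{main} by
$$\frac C{|\omega|}\Big(\frac{\log(2+t|\omega|)}t+1\Big)\le C .$$
This proves iii). \qed

\section{Appendix: a computation on the self-similar profile}

Let $a>0$. The Frenet system of $T^a$ contains the equation $n'=-aT^a+\frac s2b$. Therefore
$$\Im Z_R=\int\varphi\Big(\frac sR\Big)b\,ds=\int_{|s|\ge1}\varphi\Big(\frac sR\Big)\frac{2n'}s\,ds+2a\int_{|s|\ge1}\varphi\Big(\frac sR\Big)\frac{T^a}s\,ds+O(1).$$
An integration by parts shows that the first integral on the right is bounded uniformly in $R\geq1$. In the second one we use $T^a(s)=A^\pm+O(1/|s|)$. We obtain
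$$\Im Z_R=2a\,(A^+-A^-)\log R+O(1),$$
and $|A^+-A^-|=2\sqrt{1-e^{-\pi a^2}}$ is not zero, by \eqref{angle}.

\end{document}
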